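\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{The dimension of random attractors of rough differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a formula for the dimension of the random attractor of a rough differential equation driven by fractional Brownian motion with Hurst index $H>1/4$. We assume dissipativity and a H\"ormander condition for the linearized equation, but no hyperbolicity. The Lebesgue integral of the singular value function of the flow has a deterministic growth rate $P(s)$. The Hausdorff and box dimensions of the attractor both equal $s_*=\max\{s:P(s)\geq0\}$ whenever this number is not an integer. The result appears to be new for Brownian noise as well. It implies that the attractors of the stochastic Lorenz 96 model and of Galerkin truncations of the stochastic Navier--Stokes equations have non-integer dimension at weak damping.
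\end{abstract}

\maketitle

\section*{Introduction}

Consider a rough differential equation in $\R^m$,
\begin{equation}\label{eq:rde}
dy_t=V_0(y_t)\,dt+\sum_{i=1}^dV_i(y_t)\,d\mathbf X^i_t,
\end{equation}
driven by the lift of a fractional Brownian motion with Hurst index $H\in(1/4,1)$. Bailleul, Riedel and Scheutzow \cite{BRS17} showed that its solution flow $\varphi$ is a random dynamical system. Their aim was to open these equations to the study of long time behaviour, and one of the topics they point to is the Hausdorff dimension of \emph{random attractors}. The attractor $\mcA(\omega)$ of a dissipative equation is the compact set on which solutions started in the remote past accumulate at time $0$. It may be a single point, but for chaotic equations it is expected to be a fractal.

The classical results bound its dimension from above. Let $\alpha_1\geq\dots\geq\alpha_m$ be the singular values of a matrix, and set $\Phi^s=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k}$ for $s\in[k,k+1]$. If the \emph{supremum} of $\Phi^s(D\varphi_n)$ over the attractor decays exponentially, then the dimension is at most $s$. This is due to Douady and Oesterl\'e \cite{DO80} for deterministic systems, and to Crauel and Flandoli \cite{CF98}, Debussche \cite{Deb98} and Langa and Robinson \cite{LR06} for random ones. The bound is governed by the worst orbit, so it cannot be expected to be sharp.

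\medskip

In this work we compute the dimension. The right quantity is obtained by replacing the supremum with a \emph{Lebesgue integral} over a forward invariant set $B(\omega)$. Under a H\"ormander condition for the linearized equation, we show that
\[
P(s)=\lim_{n\to\infty}\frac1n\log\int_{B(\omega)}\Phi^s\big(D\varphi_n(\omega,x)\big)\,dx
\]
exists and is deterministic, and that almost surely
\[
\dim_H\mcA(\omega)=\dim_B\mcA(\omega)=s_*:=\max\{s\,:\,P(s)\geq0\},
\]
provided $s_*$ is not a positive integer. In the integer case we obtain only that both dimensions lie between $\sup\{s:P(s)>0\}$ and $s_*$. We make no assumption on Lyapunov exponents or invariant splittings, and the noise may be additive and very degenerate. The formula applies to the Lorenz 96 model and to the Galerkin--Navier--Stokes equations with Brownian forcing, whose attractors have dimension strictly between $m-1$ and $m$ at weak damping. For every $H>1/4$ we also give an equation whose attractor has dimension strictly between $3$ and $4$.

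\medskip

The closest earlier results are of three kinds. First, Ledrappier and Young \cite{LY88} proved that, for sufficiently random compositions of independent diffeomorphisms, the sample measures have the Kaplan--Yorke dimension; see \cite{LX06,BL26} for later work on the dimension of sample and stationary measures. These results concern measures, and the Kaplan--Yorke dimension bounds that of the attractor only from below. It is the number obtained when the logarithm in $P(s)$ is moved inside the integral. Second, dimension formulas for sets in terms of $\Phi^s$ go back to Falconer's work on self-affine sets \cite{Fal88}. They were extended to randomly perturbed self-affine sets in \cite{JPS07} and to nonlinear iterated function systems in \cite{FS22}. These works rely on uniform contraction and a symbolic coding, and neither is available for \eqref{eq:rde}. Third, formulas of the type proved here were proposed on heuristic and numerical grounds in the physics literature, under the name of Lyapunov partition functions \cite{GBP88,OSY89,RGO90}. For fractional noise, the existence of attractors is studied in \cite{Duc22} and synchronization in \cite{BG26}. We know of no earlier proof of a dimension formula for the attractor of a general equation \eqref{eq:rde}, even when $H=1/2$.

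Several of our tools are borrowed. The covering is that of \cite{DO80}, and the combination of energy integrals with transversality follows \cite{Fal88,JPS07}. The proof of Lemma \ref{lem:onto} is the argument of \cite{CF10,FS13,HP13}. Volumes along nearby orbits are controlled by Yomdin's method \cite{Yom87,Gro87}, which also underlies Kozlovski's integral formula for entropy \cite{Koz98}. Good times are selected as in Pliss' lemma \cite{Pli72}. What ties these together is a simple principle: a measure built from the past of the noise, after one more unit of time, can be estimated like Lebesgue measure against functions of the future. We use it for one orbit in the upper bound, and for two orbits in the lower bound.

\medskip

Section \ref{sec:main} contains the assumptions and the main theorem. Section \ref{sec:trans} describes the effect of small translations of the driving path, and Section \ref{sec:pressure} constructs $P$. The dimension is computed in Section \ref{sec:dim}, and Section \ref{sec:ex} treats the examples. Two appendices state the known results on rough flows and on smooth parametrizations that we use.

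\subsection*{Notation and basic definitions}\mbox{}

\smallskip
\noindent$\bullet$ Fix $H\in(1/4,1)$ and $p$ with $1/H<p<\min(4,2/H)$. Let $\Omega$ be the Polish space of geometric $p$-rough paths over $\R^d$ indexed by $\R$, with its shifts $\theta_t$, as in \cite{BRS17}. We write $\omega_{s,t}$ for the increments of $\omega$ and $X_{s,t}$ for their first level. Let $\P$ be the law of the natural lift of fractional Brownian motion. It is invariant and mixing under the shifts, and almost every $\omega$ is locally $1/p$-H\"older. The $\sigma$-algebra $\mcF_s^t$ is generated by the $\omega_{u,v}$ with $s\leq u\leq v\leq t$.

\smallskip
\noindent$\bullet$ The vector fields $V_0,\dots,V_d$ are $C^\infty$. We assume throughout that no solution of \eqref{eq:rde} explodes in positive time, for any driver $\omega\in\Omega$. Each $\varphi_t(\omega,\cdot)$ is then smooth and injective with invertible derivative, and $\varphi_{t+s}(\omega,\cdot)=\varphi_t(\theta_s\omega,\cdot)\circ\varphi_s(\omega,\cdot)$. We set $f_\omega=\varphi_1(\omega,\cdot)$.

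\smallskip
\noindent$\bullet$ For an invertible matrix $D$ we have $\Phi^0(D)=1$, $\Phi^k(D)=\|\wedge^kD\|$ for integer $k$, and
\begin{equation}\label{eq:interp}
\Phi^s=(\Phi^k)^{k+1-s}(\Phi^{k+1})^{s-k},\qquad s\in[k,k+1].
\end{equation}
In particular $\Phi^s$ is submultiplicative.

\smallskip
\noindent$\bullet$ Hausdorff, box and upper box dimension are denoted by $\dim_H$, $\dim_B$ and $\overline{\dim}_B$. The $t$-energy of a measure is $I_t(\mu)=\iint|x-y|^{-t}\mu(dx)\mu(dy)$. A compact set which carries a probability measure of finite $t$-energy has Hausdorff dimension at least $t$. The letter $C$ denotes deterministic constants whose value may change.

\section{Random attractors and their pressure}\label{sec:main}

Let $U_1\subset U_2\subset\cdots$ be compact subsets of $\R^m$ of positive volume. For a global attractor one takes the ball of radius $k$ for $U_k$. For a local attractor all the $U_k$ may be equal to one trapping region.

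\medskip
\noindent\textbf{Assumption (D).} There is an $\mcF_{-\infty}^0$-measurable positive integer $\kappa(\omega)$ such that $B(\omega):=U_{\kappa(\omega)}$ satisfies $f_\omega B(\omega)\subset B(\theta_1\omega)$ almost surely. Moreover $\E\log K_\ell<\infty$ for every $\ell\geq1$, where
\[
K_\ell(\omega):=2+\sup_{\operatorname{dist}(x,B(\omega))\leq1}\Big(|x|+\|Df_\omega(x)^{-1}\|+\sum_{i=1}^\ell\|D^if_\omega(x)\|\Big).
\]

We write $K=K_1$. Note that $K_\ell(\theta_{-n}\omega)=e^{o(n)}$ almost surely. The \emph{attractor} is the decreasing intersection
\[
\mcA(\omega):=\bigcap_{n\geq0}\varphi_n\big(\theta_{-n}\omega,B(\theta_{-n}\omega)\big).
\]
It is compact and nonempty, and $f_\omega\mcA(\omega)=\mcA(\theta_1\omega)$. If $B$ absorbs bounded sets, it is the global pullback attractor.

Let $\mcL$ be the smallest linear space of vector fields which contains $V_1,\dots,V_d$ and is stable under $[V_i,\cdot\,]$ for $0\leq i\leq d$. It is a Lie algebra. The tangent lift of a vector field $V$ is $\widetilde V(x,v)=(V(x),DV(x)v)$.

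\medskip
\noindent\textbf{Assumption (H).} For every $x\in\bigcup_kU_k$ and every $v\neq0$, the vectors $\widetilde V(x,v)$, $V\in\mcL$, span $\R^{2m}$.

\medskip
This is the parabolic H\"ormander condition for the linearized equation. For $s\in[0,m]$ set
\[
Z_n^s(\omega):=\int_{B(\omega)}\Phi^s\big(D\varphi_n(\omega,x)\big)\,dx .
\]

\begin{thm}\label{thm:main}
Let $H\in(1/4,1)$, and assume \textup{(D)} and \textup{(H)}.
\begin{enumerate}
\item[(i)] For every $s\in[0,m]$, the sequence $\frac1n\log Z^s_n$ converges in $L^1(\P)$ to a constant $P(s)$, called the pressure. The function $P$ is continuous, it is convex between consecutive integers, and $P(0)=0$.
\item[(ii)] Set $s_*=\max\{s:P(s)\geq0\}$ and $s_-=\sup\{s:P(s)>0\}$, with $\sup\emptyset=0$. Almost surely,
\[
s_-\leq\dim_H\mcA(\omega)\leq\overline{\dim}_B\,\mcA(\omega)\leq s_* .
\]
\item[(iii)] If $s_*$ is not a positive integer, then almost surely
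\[
\dim_H\mcA(\omega)=\dim_B\mcA(\omega)=s_* .
\]
\end{enumerate}
\end{thm}

\section{Translations of the driving rough path}\label{sec:trans}

Let $\mcH$ be the space of smooth paths $h:\R\to\R^d$ whose derivative has compact support in $(0,1)$. Let $T_h:\Omega\to\Omega$ be the translation by $h$ \cite[Section 9.4]{FV10}. Given $h_1,\dots,h_q\in\mcH$, $a\in\R^q$ and $j\in\Z$, we write $T^j_a$ for the translation by $\sum_ia_ih_i(\cdot-j)$, and $T_a=T^0_a$. A function which is measurable with respect to $\mcF_{-\infty}^j$ or to $\mcF_{j+1}^\infty$ is unchanged by $T^j_a$.

The first lemma is our substitute for independence of increments.

\begin{lem}\label{lem:kicks}
Let $h_1,\dots,h_q\in\mcH$, and let $\pi$ be the uniform probability on a centred ball of $\R^q$. There is a constant $C$ such that, for all distinct integers $j_1,\dots,j_n$ and every measurable $F\geq0$,
\[
\E F\leq C^n\,\E\int F\big(T^{j_1}_{a^1}\cdots T^{j_n}_{a^n}\omega\big)\,\pi(da^1)\cdots\pi(da^n).
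\]
\end{lem}

\begin{proof}
The squared Cameron--Martin norm $\|h\|^2$ is a constant multiple of $\int|\widehat{h'}(\xi)|^2|\xi|^{2H-1}d\xi$. It is finite on $\mcH$ and invariant under time shifts. Let $h_{\mathbf a}$ be the total translation associated with $\mathbf a=(a^1,\dots,a^n)$. The lift commutes almost surely with this translation \cite[Chapter 15]{FV10}. So the Cameron--Martin theorem gives
\[
\E F(T_{h_{\mathbf a}}\omega)=\E\Big[F\exp\big(\mathcal I(h_{\mathbf a})-\tfrac12\|h_{\mathbf a}\|^2\big)\Big],
\]
where the Wiener integral $\mathcal I(h_{\mathbf a})$ is linear in $\mathbf a$. Under $\pi^{\otimes n}$ the coordinates of $\mathbf a$ are centred and uncorrelated. Hence the average of the exponent is a deterministic number $-cn$. By Jensen's inequality, the average of the exponential is at least $e^{-cn}$.
\end{proof}

Let $\Psi_t(\omega,x,v)=(\varphi_t(\omega,x),D\varphi_t(\omega,x)v)$ be the linearized flow.

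\begin{lem}\label{lem:onto}
Assume \textup{(H)}. For almost every $\omega$, the linear map
\[
\mcH\ni h\longmapsto\frac{d}{d\epsilon}\Big|_{\epsilon=0}\Psi_1(T_{\epsilon h}\omega,x,v)\in\R^{2m}
\]
is onto for all $x\in\bigcup_kU_k$ and all $v\neq0$.
\end{lem}

\begin{proof}
Set $\beta=\min(2/p,1)>H$. For fixed $s$, the Gaussian sequence $2^{kH}X_{s,s+2^{-k}}$ is stationary and its correlations tend to $0$. It is therefore ergodic, and it accumulates at every point of $\R^d$. So almost every $\omega$ is $1/p$-H\"older and has the following property: for every rational $s\in[0,1)$ and every $u\neq0$, the quantity $\langle u,X_{s,t}\rangle$ is not $O((t-s)^\beta)$ as $t\downarrow s$.

Fix such an $\omega$, and suppose that the map is not onto at $z=(x,v)$. By \eqref{eq:duhamel} there is a $\zeta\neq0$ such that the function
\[
c_V(t):=\big\langle\zeta,\,D\Psi_t(z)^{-1}\widetilde V(\Psi_t(z))\big\rangle
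\]
vanishes on $[0,1]$ for $V=V_1,\dots,V_d$.

Let $V$ be any vector field with $c_V\equiv0$. The expansion \eqref{eq:davie} gives $\sum_{i\geq1}c_{[V_i,V]}(s)X^i_{s,t}=O((t-s)^\beta)$. Hence $c_{[V_i,V]}$ vanishes at rational times, and so identically, for each $i\geq1$. Iterating, all the coefficients of $\omega$ in \eqref{eq:davie} vanish, and that expansion then gives $c_{[V_0,V]}\equiv0$. It follows that $c_V(0)=0$ for every $V\in\mcL$, which contradicts (H).
\end{proof}

\begin{prop}\label{prop:density}
Assume \textup{(H)}, and let $k_0\geq1$ and $\eta>0$. There exist an event $\Omega_0\in\mcF_0^1$ with $\P(\Omega_0)>1-\eta$, paths $h_1,\dots,h_q\in\mcH$, a uniform probability $\pi$ on a centred ball of $\R^q$, and constants $\delta_0\in(0,1]$ and $C$, with the following properties. For $\omega\in\Omega_0$ we have $\|Df_\omega\|\leq C$ within distance $1$ of $U_{k_0}$. For every $\omega\in\Omega$, $x\in U_{k_0}$ and $0<|y-x|\leq\delta_0$, and all measurable $F,g\geq0$,
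\begin{align}
\int\one_{\Omega_0}(T_a\omega)\,F\big(f_{T_a\omega}x,f_{T_a\omega}y\big)\,\pi(da)&\leq C|x-y|^{-m}\int_{\R^{2m}}F,\label{eq:two}\\
\int\one_{\Omega_0}(T_a\omega)\,g\big(f_{T_a\omega}x\big)\,\pi(da)&\leq C\int_{\R^m}g.\label{eq:one}
\end{align}
\end{prop}

\begin{proof}
By inner regularity there is a compact set $\mathcal K$ of rough paths on $[0,1]$, all satisfying the conclusion of Lemma \ref{lem:onto}, such that $\Omega_0=\{\omega|_{[0,1]}\in\mathcal K\}$ has probability greater than $1-\eta$. The bound on $Df_\omega$ follows from continuity. For $t\in[0,1]$ and $|v|=1$ set
\[
\Theta(a;\omega,x,t,v):=\Big(f_{T_a\omega}x,\ \int_0^1Df_{T_a\omega}(x+utv)\,v\,du\Big).
\]
For $t=0$ this is $\Psi_1(T_a\omega,x,v)$. For $t>0$ the second component is $t^{-1}(f_{T_a\omega}(x+tv)-f_{T_a\omega}x)$.

Surjectivity is an open condition. By compactness we can thus choose $h_1,\dots,h_q$ and $c>0$ such that, for all $\omega\in\Omega_0$, $x\in U_{k_0}$ and $|v|=1$, the matrix $J=D_a\Theta(0;\omega,x,0,v)$ is onto and $|Ja|\geq2c|a|$ on $(\ker J)^\perp$. By uniform continuity there are $a_0,\delta_0>0$ such that $\|D_a\Theta-J\|\leq c$ for $|a|\leq2a_0$ and $t\leq\delta_0$.

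On each slice of the ball $\{|a|\leq2a_0\}$ parallel to $(\ker J)^\perp$, the map $\Theta$ is then injective, with Jacobian at least $c^{2m}$. Hence $\int_{|a|\leq2a_0}\widetilde F(\Theta)\,da\leq C\int\widetilde F$ for every $\widetilde F\geq0$. Write $y=x+tv$ and take $\widetilde F(x',w)=F(x',x'+tw)$, whose integral is $t^{-m}\int F$. We get
\[
\int_{|a|\leq2a_0}F\big(f_{T_a\omega}x,f_{T_a\omega}y\big)\,da\leq C|x-y|^{-m}\int F,\qquad\omega\in\Omega_0 .
\]

Let $\pi$ be uniform on $\{|a|\leq a_0\}$, and let $\omega\in\Omega$ be arbitrary. Either the integrand in \eqref{eq:two} vanishes, or $T_{a'}\omega\in\Omega_0$ for some $|a'|\leq a_0$. In the second case, apply the last inequality to $T_{a'}\omega$. This proves \eqref{eq:two}. To obtain \eqref{eq:one}, take $|y-x|=\delta_0$ and $F(x',y')=g(x')\one_{|y'-x'|\leq C}$.
\end{proof}

From now on (D) and (H) are in force. Given $k_0$ and $\Omega_0$ as above, we set
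\[
G:=\Omega_0\cap\{\kappa\leq k_0\}\cap\{\kappa\circ\theta_1\leq k_0\}.
\]
The probability of $G$ can be made as close to $1$ as we wish.

\section{Existence of the pressure}\label{sec:pressure}

By a \emph{weight} we mean a maximum $\psi$ of finitely many functions $\Phi^s$. Weights are submultiplicative. Given a weight, set
\[
W_n(\omega,x)=\psi\big(D\varphi_n(\omega,x)\big),\qquad Z_n(\omega)=\int_{B(\omega)}W_n(\omega,x)\,dx,\qquad P_\psi=\liminf_{n\to\infty}\frac1n\E\log Z_n .
\]
There is a constant $C_0$, depending only on $m$ and $\vol U_1$, such that
\begin{equation}\label{eq:crude}
|\log Z_n|\leq C_0\sum_{0\leq j<n}\log K\circ\theta_j,\qquad n\geq1.
\end{equation}
So $P_\psi$ is finite and the sequence $\frac1n\log Z_n$ is uniformly integrable.

The variable $Z_n$ depends on the past through $\kappa$. To remove this dependence we introduce
\[
g_n(\omega,x):=\sum_{k=1}^{k_0}\one_{U_k}(x)\,\frac{W_n(\omega,x)}{\int_{U_k}W_n(\omega,y)\,dy}.
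\]
This function is $\mcF_0^n$-measurable in $\omega$, and its integral in $x$ is $k_0$. For almost every $\omega\in G$, all $x\in B(\omega)$ and all $n\geq1$,
\begin{equation}\label{eq:Wg}
W_n(\omega,x)\leq C\,W_{n-1}(\theta_1\omega,f_\omega x)\leq C\,Z_{n-1}(\theta_1\omega)\,g_{n-1}(\theta_1\omega,f_\omega x).
\end{equation}

The next proposition says that measures chosen without knowledge of the future cannot gain weight faster than Lebesgue measure.

\begin{prop}\label{prop:growth}
For every weight $\psi$ and every $\eps>0$ there are arbitrarily large integers $L$ with the following property. For $1\leq j\leq n$, let $\nu_{n,j}$ be an $\mcF_{-\infty}^{-jL}$-measurable random probability measure, almost surely carried by $B(\theta_{-jL}\omega)$. Then almost surely
\[
\limsup_{n\to\infty}\frac1{nL}\sum_{j=1}^n\log\int W_L(\theta_{-jL}\omega,x)\,\nu_{n,j}(dx)\leq P_\psi+\eps .
\]
\end{prop}

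\begin{proof}
Choose $G$ so large that $(m+C_0)\,\E[\one_{G^c}\log K\circ\theta_i]\leq\eps/2$ for all $i$. The constants below depend on $G$ but not on $L\geq2$. Write $\omega_j=\theta_{-jL}\omega$ and
\[
\xi_{n,j}:=\one_{\Omega_0}(\omega_j)\int_{U_{k_0}}g_{L-1}\big(\theta_1\omega_j,f_{\omega_j}x\big)\,\nu_{n,j}(dx).
\]
If $\omega_j\in G$ we use \eqref{eq:Wg}. Otherwise we use \eqref{eq:crude} and the bound $W_L\leq\prod_{i<L}K^m\circ\theta_i$. In both cases
\begin{equation}\label{eq:block}
\log\int W_L(\omega_j,x)\,\nu_{n,j}(dx)\leq Y_L(\omega_j)+\log(1+\xi_{n,j}),
\end{equation}
where
\[
Y_L:=C+\log Z_{L-1}\circ\theta_1+(m+C_0)\,\one_{G^c}\sum_{0\leq i<L}\log K\circ\theta_i .
\]

Apply Lemma \ref{lem:kicks} to $\prod_j(1+\xi_{n,j})$, with translations at the times $-L,\dots,-nL$. The translation $T_a^{-jL}$ does not change $\xi_{n,i}$ for $i>j$. It also changes neither $\nu_{n,j}$ nor $g_{L-1}(\theta_1\omega_j,\cdot)$. By \eqref{eq:one}, the average of $\xi_{n,j}$ over this translation is at most $Ck_0$, whatever the other translations are. Integrating in the order $j=1,2,\dots,n$, we find
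\[
\E\prod_{j=1}^n(1+\xi_{n,j})\leq C^n .
\]
By Markov's inequality and the Borel--Cantelli lemma, $\sum_j\log(1+\xi_{n,j})\leq Cn$ for all large $n$. Now apply the ergodic theorem for $\theta_L$ to \eqref{eq:block}. The upper limit in the statement is at most
\[
\frac CL+\frac1L\E\log Z_{L-1}+\frac\eps2 .
\]
This is smaller than $P_\psi+\eps$ for infinitely many $L$.
\end{proof}

Let $Q^N_\omega$ be the probability on $B(\theta_{-N}\omega)$ with density $W_N(\theta_{-N}\omega,\cdot)/Z_N(\theta_{-N}\omega)$. Let $\mu^N_\omega$ be its image under $\varphi_N(\theta_{-N}\omega,\cdot)$. The measure $\mu^N_\omega$ is $\mcF_{-\infty}^0$-measurable and is carried by $B(\omega)$.

\begin{prop}\label{prop:pressure}
For every weight, $\frac1n\log Z_n\to P_\psi$ in $L^1(\P)$, and almost surely
\begin{equation}\label{eq:limsup}
\limsup_{N\to\infty}\frac1N\log Z_N(\theta_{-N}\omega)\leq P_\psi .
\end{equation}
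\end{prop}

\begin{proof}
Take $\eps$ and $L$ as in Proposition \ref{prop:growth}, and write $N=nL+i$ with $0\leq i<L$. By submultiplicativity,
\[
Z_N(\theta_{-N}\omega)\leq Z_i(\theta_{-N}\omega)\prod_{j=1}^n\int W_L(\theta_{-jL}\omega,x)\,\mu^{N-jL}_{\theta_{-jL}\omega}(dx).
\]
The first factor is $e^{o(n)}$. Proposition \ref{prop:growth}, applied for each $i$, gives \eqref{eq:limsup}, since $\eps$ is arbitrary.

By stationarity and uniform integrability, $\E(\frac1N\log Z_N-P_\psi)^+\to0$. By the definition of $P_\psi$, the mean of the negative part then tends to $0$ as well.
\end{proof}

We set $P(s):=P_{\Phi^s}$. Clearly $P(0)=0$. Since $|\log Z_n^s-\log Z_n^{s'}|\leq|s-s'|\sum_{j<n}\log K\circ\theta_j$, the function $P$ is Lipschitz. H\"older's inequality and \eqref{eq:interp} show that it is convex on each interval $[k,k+1]$. This proves part (i) of Theorem \ref{thm:main}.

\section{Dimension of the attractor}\label{sec:dim}

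\subsection{The upper bound}

We iterate the Douady--Oesterl\'e covering. The centres of the balls depend only on the past, so Proposition \ref{prop:growth} applies to them.

\begin{prop}\label{prop:upper}
If $0<s\leq m$ and $P<0$ on $[s,m]$, then $\overline{\dim}_B\,\mcA(\omega)\leq s$ almost surely.
\end{prop}

\begin{proof}
Let $k$ be the integer with $k<s\leq k+1$, and let $\psi=\max(\Phi^s,\Phi^{k+1},\dots,\Phi^m)$. The $L^1$ convergence in Proposition \ref{prop:pressure} shows that $P_\psi<0$. For a matrix $D$ set $\tau(D)=\min(\alpha_{k+1}(D),1)$. Then
\begin{equation}\label{eq:count}
\tau^s\prod_{i=1}^m\max(1,\alpha_i/\tau)\leq\psi .
\end{equation}
Indeed, the left side is $\Phi^s$ if $\alpha_{k+1}\leq1$, and otherwise it is $\Phi^j$ for some $j\geq k+1$. Take $L$ from Proposition \ref{prop:growth} with $\eps=|P_\psi|/2$; it will be chosen large.

\smallskip
\emph{A tree of balls.} For each $n$ we define finite families of closed balls at the levels $j=n,n-1,\dots,0$. The balls of level $j$ are centred in $B_j:=B(\theta_{-jL}\omega)$. With a closed grid cube of diameter $\varrho$ which meets $B_j$ we associate a ball of radius $\varrho$, centred at the lexicographically smallest point of the intersection. This ball contains the cube.

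At level $n$ we take all the grid cubes of diameter $e^{-n}$ which meet $B_n$. There are at most $e^{mn+o(n)}$ of them. Now consider a ball of level $j\geq1$ with centre $x$ and radius $\varrho$. Put $D=D\varphi_L(\theta_{-jL}\omega,x)$ and $\tau=\tau(D)$. Its children are given by the grid cubes of diameter $\tau\varrho$ which meet both $B_{j-1}$ and the closed $\tau\varrho$-neighbourhood of the ellipsoid
\[
\big\{\varphi_L(\theta_{-jL}\omega,x)+Du\,:\,|u|\leq\varrho\big\}.
\]
By \eqref{eq:count} there are at most $C_m\tau^{-s}\psi(D)$ children, where $C_m$ depends only on $m$.

Let $\Sigma_{n,j}$ be the sum of $\varrho^s$ over the balls of level $j$. Let $\nu_{n,j}$ give mass $\varrho^s/\Sigma_{n,j}$ to the centre of each of them. This measure is $\mcF_{-\infty}^{-jL}$-measurable, and
\[
\Sigma_{n,j-1}\leq C_m\,\Sigma_{n,j}\int W_L(\theta_{-jL}\omega,x)\,\nu_{n,j}(dx).
\]
By Proposition \ref{prop:growth}, $\limsup\frac1n\log\Sigma_{n,0}\leq m+\log C_m-L|P_\psi|/2$. We fix $L$ so that this is negative. Then $\sum_n\Sigma_{n,0}<\infty$ almost surely.

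\smallskip
\emph{The leaves cover the attractor.} Almost surely there is an increasing sequence $\Lambda_n=e^{o(n)}$, $\Lambda_n\geq1$, such that for large $n$ and all $j\leq n$ the norms of $D\varphi_L$, $(D\varphi_L)^{-1}$ and $D^2\varphi_L$ at $\theta_{-jL}\omega$ are at most $\Lambda_n$ within distance $e^{-n}$ of $B_j$. All the radii in the $n$-th tree are at most $e^{-n}$, and $\tau\geq1/\Lambda_n$. So for $n\geq n_0(\omega)$ the following holds on each ball of the tree. The map $\varphi_L$ differs from its linearization at the centre by at most $\Lambda_n\varrho^2\leq\tau\varrho$. The function $\tau(D\varphi_L)$ differs from its value at the centre by a relative error of at most $\Lambda_n^2e^{-n}$.

A point $z\in\mcA(\omega)$ has a backward orbit $z_j\in B_j$. By the first property, for $n\geq n_0$ there is a branch of the $n$-th tree whose ball of level $j$ contains $z_j$, for each $j$. By the second property, after increasing $n_0$, the last ball of this branch has a radius within a factor $2$ of
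\[
\varrho_n(z):=e^{-n}\prod_{j=1}^n\tau\big(D\varphi_L(\theta_{-jL}\omega,z_j)\big).
\]

Let $r$ be small, and let $n=n(z)$ be the first integer with $2\varrho_n(z)\leq r$. Uniformly in $z$, we have $n_0<n\leq1+\log(2/r)$. Also $\varrho_n(z)\geq\varrho_{n-1}(z)/(e\Lambda_n)$. So $z$ lies in a ball of level $0$ of one of the trees, with radius between $r^{1+o(1)}$ and $r$. The number of such balls is at most $r^{-s-o(1)}\sum_n\Sigma_{n,0}$, which proves the claim.
\end{proof}

\subsection{Weighted volume of tubes}

Given $\eps,\delta>0$, define the tube
\begin{align*}
S_n(\omega,x,r):=\big\{y\,:\ &|\varphi_i(\omega,y)-\varphi_i(\omega,x)|\leq\delta e^{-\eps(n-i)}\text{ for }0\leq i\leq n,\\
&\text{and }|\varphi_n(\omega,y)-\varphi_n(\omega,x)|\leq r\big\}.
\end{align*}
The next estimate holds along every orbit, however irregular. This is why no hyperbolicity is needed.

\begin{lem}\label{lem:tube}
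Let $s\in[0,m]$ and $\eps>0$. There are random variables $\delta(\omega)\in(0,1]$ and $M(\omega)<\infty$ such that almost surely, for all $0<r\leq\delta\leq\delta(\omega)$, all $n\geq0$ and all $x\in B(\theta_{-n}\omega)$,
\[
\int_{S_n(\theta_{-n}\omega,x,r)}\Phi^s\big(D\varphi_n(\theta_{-n}\omega,y)\big)\,dy\leq M(\omega)\,e^{\eps n}\,r^{s-\eps}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:interp} and H\"older's inequality we may assume that $s=k$ is an integer. The case $k=0$ is trivial. Choose $\ell\geq2$ with $\frac m\ell\max(1,2\,\E\log K)\leq\eps$. Below, $c$ denotes constants which depend only on $m$ and $\ell$, and $L$ is an integer to be chosen.

Set $\delta_j=\delta e^{-\eps j}$. For $1\leq i\leq\min(L,j)$ and $z\in B(\theta_{-j}\omega)$, consider the rescaled map
\[
u\longmapsto\delta_{j-i}^{-1}\big(\varphi_i(\theta_{-j}\omega,z+\delta_ju)-\varphi_i(\theta_{-j}\omega,z)\big),\qquad|u|\leq2 .
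\]
Since $K_\ell(\theta_{-j}\omega)=e^{o(j)}$, there is a $\delta(\omega)>0$ such that the following holds for $\delta\leq\delta(\omega)$ and all such $i,j,z$. The orbits involved stay within distance $1$ of the sets $B$ at integer times, the derivatives of orders $2,\dots,\ell$ are at most $1$, and the first derivative is at most $\Lambda=\prod_{j-i<t\leq j}K(\theta_{-t}\omega)$. Multiply the map by a fixed cutoff, supported in $\{|u|<2\}$ and equal to $1$ for $|u|\leq3/2$. The result is defined on $\R^m$, and its derivatives of orders $1,\dots,\ell$ are at most $c\Lambda$.

Cut the orbit of $x$ into $\lceil n/L\rceil$ pieces of length at most $L$. Compose the corresponding maps, and then the dilation by $\delta/r$. Call the composition $F$. If $y=x+\delta_nu$ lies in the tube, then $u$ and all its successive images lie in the closed unit ball. Near such a $u$ we have
\[
F(u)=r^{-1}\big(\varphi_n(\theta_{-n}\omega,x+\delta_nu)-\varphi_n(\theta_{-n}\omega,x)\big).
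\]

Let $I$ be a set of $k$ coordinates, $e_I$ the corresponding unit $k$-vector, and $E$ an affine plane parallel to these coordinates. Cover the part of $E$ in the closed unit ball by $3^k$ open unit cubes, and apply Lemma \ref{lem:YG} once for each factor of $F$. This covers the part of $E$ in the rescaled tube by the images of at most
\[
\mathcal N=c^{\,n/L+3}\,r^{-m/\ell}\prod_{j=1}^nK(\theta_{-j}\omega)^{m/\ell}
\]
maps $\gamma:(0,1)^k\to E$ with $\|D(F\circ\gamma)\|\leq1$. By the area formula, the integral of $|(\wedge^kDF)e_I|$ over that part of $E$ is at most $\mathcal N$.

In the original variables, the integral of $|(\wedge^kD\varphi_n)e_I|$ over each slice of the tube parallel to $E$ is thus at most $\mathcal Nr^k$. Integrate over the other coordinates and use $\Phi^k(D)\leq\sum_I|(\wedge^kD)e_I|$. The integral in the statement is at most $c\,\mathcal Nr^k$. Finally choose $L$ with $(\log c)/L\leq\eps/4$. The ergodic theorem then gives $c\,\mathcal N\leq M(\omega)e^{\eps n}r^{-\eps}$.
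\end{proof}

\subsection{The lower bound}

We show that the measures $\mu^N_\omega$ for the weight $\Phi^s$ have bounded energy along a subsequence. Two orbits which are $r$-close at time $0$ were last separated at some time $-n$. Up to small errors, such pairs have total weight $e^{nP(s)}r^s$, while the normalization contributes $e^{-2nP(s)}$. The sum over $n$ converges when $P(s)>0$.

\begin{prop}\label{prop:lower}
If $P(s)>0$, then $\dim_H\mcA(\omega)\geq s$ almost surely.
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:pressure} with $\psi=\Phi^s$, and write $P=P(s)$. Fix $\eps\in(0,s)$ with $(2m+4)\eps<P$. Fix an event $G$ of positive probability as at the end of Section \ref{sec:trans}.

\smallskip
\emph{Step 1: record times.} Let $u_N=\log Z_N-N(P-\eps)$, and let $R_N$ be the event that $u_N\geq u_j$ for all $0\leq j\leq N$. Since $u_j-u_{j-1}\leq m\log K\circ\theta_{j-1}$, we have
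\[
u_N-u_0\leq\max_{j\leq N}u_j-u_0\leq m\sum_{j=1}^N\one_{R_j}\log K\circ\theta_{j-1}.
\]
The mean of the left side is $\eps N+o(N)$. If $\P(R_j)$ tended to $0$, the mean of the right side would be $o(N)$. Hence $c_0:=\limsup\P(R_N)>0$. The event $\Pi_N=\{\theta_{-N}\omega\in R_N\}$ has the same probability as $R_N$, and on it
\begin{equation}\label{eq:pliss}
Z_N(\theta_{-N}\omega)\geq e^{n(P-\eps)}Z_{N-n}(\theta_{-N}\omega),\qquad0\leq n\leq N.
\end{equation}

\smallskip
\emph{Step 2: a good event.} Set $n_0=0$, and let $n_1<n_2<\cdots$ be the integers $n\geq1$ with $\theta_{-n}\omega\in G$. By the ergodic theorem $n_{i+1}/n_i\to1$, and $\sum_{n_i<j\leq n_{i+1}}\log K(\theta_{-j}\omega)=o(n_i)$. Combine this with \eqref{eq:limsup} and Lemma \ref{lem:tube}. We obtain deterministic constants $\delta\leq\delta_0$ and $M\geq1$, and an event $\Gamma$ with $\P(\Gamma)>1-c_0/2$, on which
\begin{align}
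Z_n(\theta_{-n}\omega)&\leq Me^{n(P+\eps)},\label{eq:G1}\\
\int_{S_n(\theta_{-n}\omega,x,r)}W_n(\theta_{-n}\omega,y)\,dy&\leq Me^{\eps n}r^{s-\eps},\label{eq:G2}\\
e^{\eps n_{i+1}}\prod_{n_i<j\leq n_{i+1}}K(\theta_{-j}\omega)&\leq Me^{2\eps n_i},\label{eq:G3}
\end{align}
for all $n,i\geq0$, $r\leq\delta$ and $x\in B(\theta_{-n}\omega)$. We claim that, for all $N$ and all $r<\delta/M$,
\begin{equation}\label{eq:energy}
\E\Big[\one_{\Gamma\cap\Pi_N}\,\mu^N_\omega\otimes\mu^N_\omega\big\{|x-y|\leq r\big\}\Big]\leq Cr^{s-\eps}.
\end{equation}

\smallskip
\emph{Step 3: the last separation.} We first note that
\begin{equation}\label{eq:lip}
|f_\omega x-f_\omega y|\geq K(\omega)^{-1}\min(|x-y|,1),\qquad x\in B(\omega),\ y\in\R^m .
\end{equation}
Indeed, suppose $|f_\omega x-f_\omega y|<1/K(\omega)$. The segment between these two points lifts to a path from $x$ of length at most $K(\omega)|f_\omega x-f_\omega y|<1$. This path ends at $y$ because $f_\omega$ is injective.

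Let $\omega\in\Gamma\cap\Pi_N$ and $x,y\in B(\theta_{-N}\omega)$. Write $x_j,y_j$ for their positions at time $-j$, and $\Delta_j=|x_j-y_j|$. Suppose that $\Delta_0\leq r$.

The pairs with $y\in S_N(\theta_{-N}\omega,x,r)$ are easy to handle. By \eqref{eq:G2}, their $Q^N_\omega\otimes Q^N_\omega$-measure is at most $Me^{\eps N}r^{s-\eps}/Z_N(\theta_{-N}\omega)$. By \eqref{eq:pliss} with $n=N$, this is at most $Cr^{s-\eps}$.

For any other pair there is a smallest $j\in\{1,\dots,N\}$ with $\Delta_j>\delta e^{-\eps j}$. Choose $i$ with $n_i<j\leq n_{i+1}$, and set $n=n_i$. By \eqref{eq:lip} and \eqref{eq:G3} we have $\Delta_n\geq\delta M^{-1}e^{-2\eps n}$. This excludes $n=0$. So there is an $n$ with $1\leq n<N$ such that
\begin{equation}\label{eq:En}
\theta_{-n}\omega\in G,\qquad\delta M^{-1}e^{-2\eps n}\leq\Delta_n\leq\delta,\qquad y_{n-1}\in S_{n-1}(\theta_{1-n}\omega,x_{n-1},r).
\end{equation}
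Let $p_n(\omega)$ be the $Q^N_\omega\otimes Q^N_\omega$-measure of the pairs satisfying \eqref{eq:En}.

\smallskip
\emph{Step 4: transversality.} Fix $n$ and write $\omega'=\theta_{-n}\omega$. By submultiplicativity and \eqref{eq:pliss}, the law of $x_n$ under $Q^N_\omega$ is bounded above by the measure
\[
e^{-n(P-\eps)}\,W_n(\omega',x)\,\mu^{N-n}_{\omega'}(dx).
\]
Define
\[
F(x,y):=g_{n-1}(\theta_1\omega',x)\,\frac{W_{n-1}(\theta_1\omega',y)\,\one_{S_{n-1}(\theta_1\omega',x,r)}(y)}{\int_{S_{n-1}(\theta_1\omega',x,r)}W_{n-1}(\theta_1\omega',z)\,dz}.
\]
The denominator is positive, since the tube is a neighbourhood of $x$. The random function $F$ is $\mcF_{1-n}^0$-measurable, and its integral over $\R^{2m}$ is $k_0$.

Suppose that $\omega'\in G$, that $x,y\in B(\omega')$, and that $f_{\omega'}y\in S_{n-1}(\theta_1\omega',f_{\omega'}x,r)$. Then \eqref{eq:Wg}, \eqref{eq:G1} and \eqref{eq:G2} give
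\[
W_n(\omega',x)\,W_n(\omega',y)\leq Ce^{n(P+2\eps)}r^{s-\eps}\,F(f_{\omega'}x,f_{\omega'}y).
\]
Therefore $p_n\leq Ce^{-n(P-4\eps)}r^{s-\eps}\,\Xi_n$ on $\Gamma\cap\Pi_N$, where
\[
\Xi_n:=\one_{\Omega_0}(\omega')\iint_{\mathcal D_n}F(f_{\omega'}x,f_{\omega'}y)\,\mu^{N-n}_{\omega'}(dx)\,\mu^{N-n}_{\omega'}(dy)
\]
and $\mathcal D_n=\{(x,y):x\in U_{k_0},\ \delta M^{-1}e^{-2\eps n}\leq|x-y|\leq\delta\}$.

The variable $\Xi_n$ no longer involves $\Gamma$ or $\Pi_N$. The translation $T^{-n}_a$ changes neither $\mu^{N-n}_{\omega'}$ nor $F$. So Lemma \ref{lem:kicks}, with this single translation, and \eqref{eq:two} give $\E\,\Xi_n\leq Ce^{2m\eps n}$. Hence
\[
\sum_n\E\big[\one_{\Gamma\cap\Pi_N}\,p_n\big]\leq Cr^{s-\eps}\sum_{n\geq1}e^{-n(P-(2m+4)\eps)}\leq Cr^{s-\eps}.
\]
This proves \eqref{eq:energy}.

\smallskip
\emph{Step 5: conclusion.} Let $0<t<s-\eps$. Integrating \eqref{eq:energy} against $r^{-t-1}dr$ shows that $\E[\one_{\Gamma\cap\Pi_N}I_t(\mu^N_\omega)]$ is bounded in $N$. Moreover $\limsup\P(\Gamma\cap\Pi_N)\geq c_0/2$. By Markov's inequality there is a $C$ with $\limsup\P(I_t(\mu^N_\omega)\leq C)>0$. So with positive probability, $I_t(\mu^N_\omega)\leq C$ for infinitely many $N$.

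A weak limit along these $N$ is a probability measure on $\mcA(\omega)$, because the compact sets defining $\mcA(\omega)$ decrease. Its $t$-energy is finite by lower semicontinuity. Thus $\dim_H\mcA\geq t$ on an event of positive probability. For almost every $\omega$, some $\theta_n\omega$ with $n\geq0$ lies in this event. Since $\mcA(\theta_n\omega)$ is a Lipschitz image of $\mcA(\omega)$, we get $\dim_H\mcA(\omega)\geq t$ almost surely. Now let $\eps\to0$ and $t\to s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) was proved in Section \ref{sec:pressure}. Part (ii) follows from Propositions \ref{prop:upper} and \ref{prop:lower}; the upper bound is trivial if $s_*=m$. Part (iii) is clear if $s_*=0$. If $k<s_*<k+1$, then $P(s_*)=0>P(k+1)$. Convexity on $[k,k+1]$ forces $P>0$ on $[k,s_*)$, so $s_-=s_*$.
\end{proof}

In the plane the integer case can be settled directly.

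\begin{cor}
Assume in addition that $m=2$, that the $U_k$ are connected and that $P(2)<0$. Then either $\mcA(\omega)$ is almost surely a point, or $\dim_H\mcA(\omega)=\dim_B\mcA(\omega)=s_*$ almost surely.
\end{cor}

\begin{proof}
Only the case $s_*=1$ remains. The attractor is connected, so it is a point or has Hausdorff dimension at least $1$. The first event is shift invariant, so its probability is $0$ or $1$.
\end{proof}

\section{Examples}\label{sec:ex}

In the first two examples $U_k$ is the closed centred ball of radius $k$, and $\kappa$ is constructed as follows. Suppose that there are $\mcF_{-\infty}^1$-measurable variables $a>0$ and $b\geq1$ such that
\begin{equation}\label{eq:ab}
|f_\omega x|\leq a|x|+b,\qquad|\varphi_{t-s}(\theta_s\omega,x)|\leq b\,(1+|x|)\quad\text{for }0\leq s\leq t\leq1 .
\end{equation}
Suppose also that $R:=\sum_{n\geq1}b\circ\theta_{-n}\prod_{1\leq j<n}a\circ\theta_{-j}$ is almost surely finite. Set $\chi_\omega(k)=\lceil ak+b\rceil+1$. The integers $\chi_{\theta_{-1}\omega}\circ\dots\circ\chi_{\theta_{-n}\omega}(0)$ increase with $n$ and are at most $3R$. Their limit $\kappa$ is $\mcF_{-\infty}^0$-measurable and satisfies $\kappa\circ\theta_1\geq a\kappa+b+1$. Hence $f_\omega B(\omega)\subset B(\theta_1\omega)$. Since the terms of the series $R$ tend to $0$, the family $B$ absorbs bounded sets, and $\mcA$ is the global pullback attractor.

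\subsection{Dissipative rough differential equations}

\begin{prop}
Let $H\in(1/4,1)$. Assume that $V_1,\dots,V_d$ are bounded, that all derivatives of positive order of $V_0,\dots,V_d$ are bounded, and that $\langle V_0(x),x\rangle\leq C-\gamma|x|^2$ for some $\gamma>0$. Then \textup{(D)} holds. So Theorem \ref{thm:main} applies to the global attractor as soon as \textup{(H)} holds.
\end{prop}

\begin{proof}
We use the flow transformation of \cite{RS17}. Split $[0,1]$ into $N\leq1+\eta^{-p}\|\omega\|^p_{p\text{-var};[0,1]}$ intervals on which the $p$-variation of $\omega$ is at most $\eta\leq1$. On each of them, let $\phi_t$ be the flow of the equation without drift. Then $\phi_t-\mathrm{Id}$, its derivatives, and $(D\phi_t)^{-1}-\mathrm{Id}$ are $O(\eta)$ uniformly in space. The solution is $\phi_t(z_t)$, where
\[
\dot z=D\phi_t(z)^{-1}V_0(\phi_t(z))=V_0(z)+O\big(\eta(1+|z|)\big).
\]
For $\eta$ small we get $\langle\dot z,z\rangle\leq C-\gamma|z|^2/2$. This excludes explosion and gives \eqref{eq:ab} with $a=e^{-\gamma/2}$ and $b=CN$. As $N$ is integrable, so is $\kappa$.

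The space derivatives of the transformed vector field are $O(1+|z|)$. Gronwall's lemma and the chain rule then give $\log K_\ell\leq C_\ell(\kappa+N)$, which is integrable.
\end{proof}

\begin{example}
Condition (H) holds for every drift if the noise fields include nonzero multiples of $e_i$, $\sin(x_j)e_i$ and $\cos(x_j)e_i$ for all $i,j$. Indeed, their $1$-jets span all $1$-jets at every point.
\end{example}

\subsection{Lorenz 96 and Galerkin--Navier--Stokes}

Take $H=1/2$, and consider
\begin{equation}\label{eq:euler}
dy=\big(Q(y,y)-\nu Ay\big)\,dt+\sigma\,dX .
\end{equation}
Here $\nu>0$, the matrix $A$ is symmetric positive definite, and $\sigma$ is a constant matrix which may depend on $\nu$. The map $Q$ is symmetric bilinear, with $\langle y,Q(y,y)\rangle=0$ and $\operatorname{div}Q(y,y)=0$. We consider two cases.
\begin{itemize}
\item The Lorenz 96 model: $Q(y,y)_k=(y_{k+1}-y_{k-2})y_{k-1}$ with indices modulo $m\geq7$, $A=\mathrm{Id}$, and $\sigma=\operatorname{diag}(q_k)$ with $q_1q_2\neq0$.
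\item The Galerkin truncation of the two-dimensional Navier--Stokes equations on a torus, with viscosity $\nu$, frequency cutoff at least $392$, and a forcing which is hypoelliptic in the sense of \cite[Assumption 1]{BPS24}. On the square torus it is enough to force the modes $(1,0)$ and $(1,1)$.
\end{itemize}

We use three facts, due to Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS22} in the first case and to Bedrossian and Punshon-Smith \cite{BPS24} in the second.
\begin{enumerate}
\item[(a)] The algebra $\mcL$ contains all constant vector fields, and the matrices $Q(e_k,\cdot)$ generate $\mathfrak{sl}_m(\R)$.
\item[(b)] There is a unique stationary measure $\mu$. It has a density, and its Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_m$ are well defined.
\item[(c)] $\lambda_1/\nu\to\infty$ as $\nu\to0$.
\end{enumerate}

\begin{thm}
In both models, for all sufficiently small $\nu$, the pressure has a unique zero $s_*$ in $(m-1,m)$. The global attractor satisfies $\dim_H\mcA(\omega)=\dim_B\mcA(\omega)=s_*$ almost surely. Moreover $s_*\to m$ as $\nu\to0$.
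\end{thm}

\begin{proof}
By (a), $\mcL$ contains the fields $[e_k,V_0]$, hence the linear fields $Q(e_k,\cdot)$, hence all affine fields with traceless linear part. This gives (H). The energy estimate for $y-\sigma X$ excludes explosion for every continuous driver.

We check (D). Let $z$ be the stationary solution of $dz=-\beta z\,dt+\sigma\,dX$, and set $u=y-z$. Then
\[
\frac d{dt}|u|\leq(C|z|-\gamma)|u|+C_\beta(1+|z|^2),
\]
with $C$ and $\gamma>0$ independent of $\beta$. So \eqref{eq:ab} holds with $a=\exp\int_0^1(C|z|-\gamma)\,dt$ and $b=C'\exp(C'\sup_{[0,1]}|z|)$, for any large $C'$. The variable $b$ has all moments.

The functional $\int_0^n|z|\,dt$ has mean $O(n\beta^{-1/2})$, and its Lipschitz constant along the Cameron--Martin space is $O(n^{1/2}\beta^{-1})$. By Gaussian concentration, the $L^4$ norm of $\prod_{j<n}a\circ\theta_{-j}$ decays exponentially if $\beta$ is large. Hence $\kappa\in L^2$. The drift is quadratic, so Gronwall's lemma gives $\log K_\ell\leq C_\ell\,b\,(2+\kappa)\in L^1$. This proves (D).

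We take $C'$ so large that $B(\omega)$ contains a fixed ball of positive $\mu$-measure. Almost surely, $\frac1n\log\alpha_i(D\varphi_n(\omega,x))\to\lambda_i$ for $\mu$-almost every $x$. By (b), this holds on a subset of $B(\omega)$ of positive volume. Now $\sum_i\lambda_i=-\nu\tr A<0$, so $\lambda_m\leq-\lambda_1/(m-1)$. For $s\in[m-1,m]$, Egorov's theorem gives
\[
P(s)\geq\sum_i\lambda_i-(m-s)\lambda_m\geq-\nu\tr A+\frac{m-s}{m-1}\,\lambda_1 .
\]
On the other hand $P(m)=-\nu\tr A<0$. By (c), $P(m-1)>0$ for small $\nu$, and convexity gives a unique zero $s_*$ in $(m-1,m)$. It satisfies $m-s_*\leq(m-1)\,\nu\tr A/\lambda_1$, which tends to $0$. Part (iii) of Theorem \ref{thm:main} now applies.
\end{proof}

\subsection{A fractal attractor for every Hurst index}

Since the pressure measures volume growth, it can be bounded from below by topology, without information on Lyapunov exponents. The next example is a noisy suspension of a model in the spirit of \cite{KMY84}.

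\begin{prop}
For every $H\in(1/4,1)$ there is an equation \eqref{eq:rde} on $\R^7$, with a compact trapping region, which satisfies \textup{(D)} and \textup{(H)} and for which $3<s_*<4$.
\end{prop}

\begin{proof}
Let $A\in SL_2(\Z)$ have eigenvalues $e^{\pm\lambda}$, $\lambda>0$. Let $u,v$ be nonzero linear forms with $u\circ A=e^\lambda u$ and $v\circ A=e^{-\lambda}v$. Let $N$ be the quotient of $\mathbb T^2\times\R$ by $(y,t)\mapsto(Ay,t-1)$, with the metric for which $e^{\lambda t}du$, $e^{-\lambda t}dv$ and $dt$ are orthonormal. Embed $N$ in $\R^7$. Its normal bundle is stably trivial and has rank $4>\dim N$, so it is trivial. A closed tubular neighbourhood is thus $U=N\times\{w\in\R^4:|w|\leq1\}$. We take $U_k=U$ for all $k$. We use the product metric on $U$, which does not affect the pressure.

On $U$ set $V_0=\partial_t-\frac{2\lambda}3\,w\cdot\partial_w$ and $V_i=\eta\rho E_i$. Here $\eta>0$, $\rho=1-|w|^2$, and $(E_i)$ is a basis of the affine vector fields on $\R^7$. Extend all these fields with compact support. The set $U$ is forward invariant for smooth drivers, hence for all $\omega$. By Appendix \ref{app:rde}, (D) holds.

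Where $\rho>0$, the $1$-jets of the $V_i$ span all $1$-jets. On $\partial U$ they span the $1$-jets of all multiples of $\rho$. There $V_0\rho\neq0$, and $[V_0,\rho E_i]=(V_0\rho)E_i$ modulo such multiples. So (H) holds.

For $\eta=0$, the logarithms of the singular values of $Df_\omega$ are $\lambda$, $0$, $-2\lambda/3$ (four times) and $-\lambda$, and the lifted coordinate $t$ increases by $1$. For $\eta>0$, let $\zeta(\omega)$ be the largest deviation over $U$ from these values. By dominated convergence, $\E\zeta\to0$ as $\eta\to0$. Submultiplicativity gives
\[
P(s)\leq-\lambda/3+7\,\E\zeta,\qquad s\in[4,7].
\]
Put $\zeta_n=\sum_{j<n}\zeta\circ\theta_j$. The product $\alpha_3\cdots\alpha_7$ is supermultiplicative and is at most $\alpha_3^5$. Hence $\alpha_3(D\varphi_n)\geq e^{-11\lambda n/15-\zeta_n}$ on $U$.

Fix $w$, and let $F:N\to N$ be the $N$-component of $\varphi_n(\omega,(\cdot,w))$. The flow gives a homotopy from the identity to $F$. It thus gives a lift $\widetilde F$ to $\mathbb T^2\times\R$ which commutes with the deck transformations and increases $t$ by at least $n-\zeta_n$. The form $\widetilde F^*(du\wedge dt)\wedge dv$ descends to $N$. By Stokes' theorem its integral is the same as for the identity, namely $\pm\vol N$. Its norm is at most $\Phi^2(D\varphi_n)e^{-\lambda(n-\zeta_n)}$. Integrating over $w$, we obtain $Z^2_n\geq C^{-1}e^{\lambda(n-\zeta_n)}$. Since $\Phi^3=\Phi^2\alpha_3$,
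\[
P(3)\geq4\lambda/15-(1+\lambda)\,\E\zeta .
\]
For small $\eta$ we conclude that $P(3)>0$ and that $P<0$ on $[4,7]$.
\end{proof}

\appendix

\section{Basics on flows of rough differential equations}\label{app:rde}

The following facts are contained in \cite[Chapters 10--12]{FV10} for vector fields which are bounded together with all their derivatives. In that case the logarithms of $\|D^if_\omega\|$ and $\|Df_\omega^{-1}\|$ are at most $C_i(1+\|\omega\|^p_{p\text{-var};[0,1]})$. The other statements are local, so they extend by a cutoff to equations without explosion.

For $h_1,\dots,h_q\in\mcH$, the map $(a,x)\mapsto f_{T_a\omega}x$ is smooth, and all its derivatives are jointly continuous in $(a,x,\omega|_{[0,1]})$. Indeed, the translation adds a drift to the equation, and one may treat $a$ and time as extra state variables.

The linearized flow $\Psi$ solves \eqref{eq:rde} with the fields $\widetilde V_i$, and lifting preserves brackets. For $z=(x,v)$ and $h\in\mcH$,
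\begin{equation}\label{eq:duhamel}
\frac d{d\epsilon}\Big|_{\epsilon=0}\Psi_1(T_{\epsilon h}\omega,z)=D\Psi_1(z)\sum_{i=1}^d\int_0^1D\Psi_t(z)^{-1}\widetilde V_i(\Psi_t(z))\,\dot h^i_t\,dt .
\end{equation}
If $\omega$ is $1/p$-H\"older, the Euler estimate for $(\Psi,D\Psi^{-1})$ shows that the functions $c_V$ of Lemma \ref{lem:onto} satisfy
\begin{equation}\label{eq:davie}
c_V(t)-c_V(s)=c_{[V_0,V]}(s)(t-s)+\sum_{k=1}^{\lfloor p\rfloor}\sum_{i_1,\dots,i_k=1}^dc_{[V_{i_1},\dots[V_{i_k},V]\dots]}(s)\,\omega^{i_1\dots i_k}_{s,t}+o(t-s).
\end{equation}

\section{Basics on smooth parametrizations}

Fix $1\leq k\leq m$ and $\ell\geq1$, and let $\mathcal Q=(0,1)^k$. Call a $C^\ell$ map $\mathcal Q\to\R^m$ a \emph{chart} if its derivatives of orders $1,\dots,\ell$ are bounded by $1$. The Yomdin--Gromov lemma \cite{Yom87,Gro87} provides a constant $c=c(m,\ell)$ with the following property. If $F:\mathcal Q\to\R^m$ is $C^\ell$ and $\|D^\ell F\|\leq1$, then there are at most $c$ maps $\gamma:\mathcal Q\to\mathcal Q$ of class $C^\ell$ whose images cover $\{|F|\leq1\}$, and for which each $F\circ\gamma$ is a chart. A detailed proof of the underlying semialgebraic statement is given in \cite{Bur08}. We use the lemma in its usual iterable form.

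\begin{lem}\label{lem:YG}
Let $\sigma$ be a chart, and let $g:\R^m\to\R^m$ have derivatives of orders $1,\dots,\ell$ bounded by $\Lambda\geq1$. There are at most $c(m,\ell)\Lambda^{m/\ell}$ maps $\gamma:\mathcal Q\to\mathcal Q$ of class $C^\ell$ whose images cover $\{|g\circ\sigma|\leq1\}$, and for which each $g\circ\sigma\circ\gamma$ is a chart.
\end{lem}

\begin{proof}
By the chain rule, $\|D^\ell(g\circ\sigma)\|\leq c\Lambda$. Cover $\mathcal Q$ by $O(\Lambda^{k/\ell})$ open subcubes of side $(c\Lambda)^{-1/\ell}$. Rescale each of them to $\mathcal Q$ and apply the Yomdin--Gromov lemma.
\end{proof}

\end{document}
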